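\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\wN}{\widetilde N}
\newcommand{\kk}{\mathfrak k}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Flexibility of weakly harmonic maps]{Killing fields, focal points and sharp criteria for the flexibility of weakly harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
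\subjclass[2020]{58E20, 53C43, 35B65, 53C22}
\keywords{Weakly harmonic map, conservation law, $h$-principle, Killing field, focal point}

\begin{abstract}
Consider maps from domains of dimension at least three. Call a closed target flexible if every smooth map into it is a weak $H^1$ limit of nowhere continuous weakly harmonic maps with the same boundary values. We prove that a target with finite fundamental group is flexible if and only if its universal cover has no nonzero Killing field. Thus Noether's conservation laws are the only obstruction, for every metric and in every dimension. We also classify all closed surfaces. Every weakly harmonic map into a surface is smooth if and only if the surface has no focal points or is finitely covered by a torus with a nonzero Killing field. All other surfaces are flexible, except those covered by a sphere of revolution. For targets with transitive geodesic flow, focal points alone decide between smoothness and flexibility. The main tool is a Hahn--Banach type theorem for the relaxation of the $L^1$ norm of the tension field.
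\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Let $(M^n,g)$ be a smooth Riemannian manifold without boundary, and let $N\subset\R^L$ be a closed connected smooth submanifold of dimension at least two, with second fundamental form $A$. A map $u\in H^1_{\rm loc}(M,N)$ is \emph{weakly harmonic} if its tension field
\[
\tau(u)=\Delta_g u-A(u)(du,du)
\]
vanishes in the sense of distributions. Such maps are smooth when $n=2$, by H\'elein's theorem \cite{Helein}. For $n=3$, Rivi\`ere \cite{Riviere} constructed everywhere discontinuous ones with values in the round sphere; see also Ziener \cite{Ziener} for nonconstant solutions with constant trace.

For $n\ge3$, regularity theory has therefore concentrated on stationary maps \cite{Evans,Bethuel,Lin,NV}, whose singular sets are still being investigated \cite{JLY}. The theory of $J$-holomorphic maps runs in parallel, under stationarity \cite{Wang03} or local approximability by smooth maps \cite{RT,Caniato}. Recently Guo, Liu and Wang \cite{GLW} derived $\e$-regularity for $J$-holomorphic maps from a conservation law, and proved that stationary ones are smooth if the target has no nonconstant $J$-holomorphic sphere. The model for the latter result is the following theorem.

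\begin{Thm}[Lin \cite{Lin}]\label{thm:Lin}
If there is no nonconstant smooth harmonic map $S^l\to N$ for $2\le l\le n-1$, then every stationary harmonic map from $M^n$ into $N$ is smooth.
\end{Thm}

Two long-standing problems ask what remains without stationarity. Lin and Wang \cite{LW} conjectured that Theorem \ref{thm:Lin} holds for all weakly harmonic maps. The second problem is whether weak $H^1$ limits of weakly harmonic maps are weakly harmonic; see \cite[Question A]{Wang05}.

Two mechanisms are known to give positive answers. Convex functions on the target yield subharmonic functions on the domain, and can force regularity \cite{HKW}. A Killing field $X$ yields Noether's conservation law
\begin{equation}\label{eq:Noether}
\Div_g\langle X(u),du\rangle=0,
\end{equation}
which survives weak limits. This solves the second problem for round spheres \cite{Chen} and for homogeneous targets \cite{TW}. Both mechanisms require very special targets, so it is natural to ask whether there are others.

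\medskip
\noindent\textbf{Question.} \emph{Exactly which targets impose regularity on weakly harmonic maps, or any constraint on their weak limits? Are symmetry and convexity the only sources of such rigidity?}

\subsection{Main results}
We answer this question for three classes of targets. Throughout, $n\ge3$ is fixed and $\pi:\wN\to N$ is the universal Riemannian cover. The following notion expresses the absence of any rigidity.

\begin{definition}\label{def:flexible}
The target $N$ is \emph{flexible} if for every $(M^n,g)$, every open $U\Subset M$ and every smooth $u:M\to N$, there are maps $u_k\in H^1_{\rm loc}(M,N)$ such that
\begin{enumerate}
\item[(a)] $u_k$ is weakly harmonic in $U$, $u_k=u$ outside $U$, and $u_k-u\in H^1_0(U)$;
\item[(b)] the essential range of $u_k$ on each nonempty open subset of $U$ is all of $N$;
\item[(c)] $u_k\rightharpoonup u$ weakly in $H^1(U)$.
\end{enumerate}
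\end{definition}

If $M$ is closed, one may take $U=M$. When $\pi_1(N)$ is finite, let $\kk$ be the space of Killing fields of $\wN$, and set
\[
|\xi|_{\kk}=\max\big\{\langle X,\widetilde\xi\rangle:\ X\in\kk,\ \|X\|_\infty\le1\big\},\qquad \xi\in TN .
\]
This does not depend on the lift $\widetilde\xi$ of $\xi$. A smooth map $u$ satisfies $|\tau(u)|_\kk=0$ exactly when its local lifts satisfy all the conservation laws \eqref{eq:Noether}.

\begin{theorem}[Conservation laws are the only obstruction]\label{thm:finite}
Suppose that $\pi_1(N)$ is finite.
\begin{enumerate}
\item[\upshape(i)] $N$ is flexible if and only if $\wN$ has no nonzero Killing field.
\item[\upshape(ii)] For every smooth $u:M\to N$ and every open $U\Subset M$,
\[
\inf\Big\{\liminf_{k\to\infty}\int_U|\tau(u_k)|:\ u_k\in C^\infty(M,N),\ u_k\to u\text{ in }W^{1,1}(U)\Big\}=\int_U|\tau(u)|_\kk .
\]
\end{enumerate}
\end{theorem}

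No genericity or curvature assumption is made. Every ellipsoid with pairwise distinct axes is flexible, however close it is to the round sphere. So is every closed simply connected Ricci-flat manifold, by Bochner's theorem. So is the K3 surface with an arbitrary Riemannian metric, since it has no nontrivial circle action \cite{AH}. Part (ii) gives a converse to the argument of \cite{TW}: smooth $W^{1,1}$ limits of smooth maps with $\|\tau\|_{L^1}\to0$ are always harmonic if and only if $\wN$ is homogeneous.

Recall that $N$ has \emph{no focal points} if $\langle J,J'\rangle(t)>0$ for all $t>0$ and every nontrivial Jacobi field with $J(0)=0$. This is weaker than nonpositive curvature and stronger than the absence of conjugate points \cite{Gulliver}.

\begin{theorem}[Classification of surfaces]\label{thm:surfaces}
Let $N$ be a closed surface with an arbitrary smooth metric.
\begin{enumerate}
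\item[\upshape(i)] If $N$ has no focal points, or is finitely covered by a torus with a nonzero Killing field, then every weakly harmonic map into $N$ is smooth.
\item[\upshape(ii)] If $\wN$ is a sphere with a nonzero Killing field, then there are singular weakly harmonic maps into $N$, but $N$ is not flexible.
\item[\upshape(iii)] In every other case $N$ is flexible.
\end{enumerate}
\end{theorem}

Weak limits of smooth harmonic maps are weakly harmonic, because they are harmonic off a closed set of zero capacity \cite[Proposition 1.4]{Lin}. Hence, for aspherical surfaces, full regularity, partial regularity and weak compactness are all equivalent to the condition in (i). Such surfaces have no harmonic $2$-spheres. The theorem therefore replaces the criterion conjectured by Lin and Wang, which is not sufficient, by a necessary and sufficient one; see also Remark \ref{rem:spheres}.

\begin{theorem}[Transitive geodesic flows]\label{thm:transitive}
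Suppose that the geodesic flow on the unit tangent bundle of $N$ is topologically transitive. If $N$ has no focal points, then every weakly harmonic map into $N$ is smooth. Otherwise $N$ is flexible.
\end{theorem}

Two cases are not settled here. We do not classify targets of dimension at least three with infinite fundamental group and nontransitive geodesic flow. Also, Theorem \ref{thm:finite}(ii) gives no energy bound, so it does not decide weak $H^1$ compactness when $\wN$ has Killing fields but is not homogeneous.

We now describe the proofs. A tension $\xi$ can be cancelled by inserting many tiny copies of a map $w:\R^n\to N$ that behaves at infinity like the potential of a point charge $\xi$. What is left is the tension of the copies. The infimum of $\|\tau(w)\|_{L^1}$ defines a function $c$ on $TN$, and an iteration shows that $N$ is flexible if $c\equiv0$. In general, $c$ is sublinear on each tangent space and constant along geodesics. Killing fields are exactly the linear functions with the latter property.

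The main difficulty is to pass from sublinear to linear. The Hahn--Banach theorem does not apply directly, because opposite tensions at different points of the domain do not cancel. We join the relevant parts of the domain to infinity by thin wires that are mapped into one geodesic. The wires cost almost nothing, since curves have zero capacity when $n\ge3$. A very large subharmonic function supported in the resulting connected set then makes the sign of the tension there irrelevant. This \emph{grounding} (Theorem \ref{thm:ground}) makes $c$ odd along a prescribed geodesic while preserving its variational property. Repeating it produces Killing fields when $\wN$ is compact. For Theorems \ref{thm:surfaces} and \ref{thm:transitive} we apply it along a ray and study the Busemann function.

Several ingredients have precedents. The effect of many small inclusions is the ``strange term'' of Cioranescu and Murat \cite{CM}. The iteration is in the spirit of Nash \cite{Nash} and of Rivi\`ere's insertion of dipoles \cite{Riviere}. The function $c$ is an analogue of the quasiconvex envelope \cite{Dacorogna}. The passage to a linear function imitates the classical proof that minimal sublinear functionals are linear.

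\medskip
\noindent\textbf{Organization of this paper.}
Section \ref{sec:profiles} contains the insertion procedure, and Section \ref{sec:costs} the basic properties of $c$. Section \ref{sec:ground} proves the grounding and duality theorems. Section \ref{sec:iteration} gives the criteria for flexibility and for smoothness. The main theorems are proved in Section \ref{sec:proofs}.

\medskip
\noindent\textbf{Notation of this paper.}
We write $E(w)=\int|dw|^2$, and $\Gamma(x)=-c_n|x|^{2-n}$ for the solution of $\Delta\Gamma=\delta_0$. Geodesics have unit speed. We use repeatedly that
\[
\tau(\gamma\circ h)=(\Delta h)\,\gamma'(h)
\]
for a geodesic $\gamma$ and a real function $h$. Fix $\eta\in C_c^\infty(B_2;[0,1])$ with $\eta=1$ on $B_1$, and set $\eta_t=\eta(\cdot/t)$. The letter $Y$ stands for $N$ or $\wN$, isometrically embedded in some $\R^L$. Its unit tangent bundle is $SY$, and $\Pi$ is the normal projection of a tubular neighborhood onto $Y$.

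\section{Profiles and insertion}\label{sec:profiles}

\subsection{Profiles}
For a smooth map $z$ with values near $Y$ we have $\tau(\Pi\circ z)=D\Pi(z)\Delta z+Q(z)(dz,dz)$, with $Q$ smooth. Hence, if $u$ takes values in a fixed compact subset of $Y$, $|e|$ is small and $v=\Pi(u+e)$, then
\begin{equation}\label{eq:perturb}
\begin{gathered}
|\tau(v)-\tau(u)-D\Pi(u)\Delta e|\le C\big(|e|(|\Delta u|+|\Delta e|+|du|^2)+|du||de|+|de|^2\big),\\
|dv-du|\le C(|e||du|+|de|).
\end{gathered}
\end{equation}

\begin{definition}
A \emph{profile} with \emph{charge} $\xi\in T_pY$ is a smooth map $w:\R^n\to Y$ such that
\[
D^j(w-p-\Gamma\xi)=O(|x|^{1-n-j})\quad\text{as }|x|\to\infty,\qquad j=0,1,2.
\]
\end{definition}

For a profile, $\Delta w$, $|dw|^2$ and $\tau(w)$ are integrable. Replacing $w$ by $w(\cdot/s)$ multiplies the charge, $\|\tau(w)\|_1$ and $E(w)$ by $s^{n-2}$. Since $\Gamma^2=O(|x|^{1-n})$, the asymptotic condition is preserved under composition with smooth maps. In particular, the profiles in $N$ are exactly the projections of the profiles in $\wN$.

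Fix a radial $\rho\in C_c^\infty(B_2\setminus\overline B_1)$ with $\rho\ge0$ and $\int\rho=1$. Put $\rho_S=S^{-n}\rho(\cdot/S)$ and $V_S=\Gamma*\rho_S$. Then $V_S$ is constant on $B_S$, equals $\Gamma$ outside $B_{2S}$, and satisfies $\|V_S\|_\infty+\|dV_S\|_2^2\le CS^{2-n}$. Thus $\exp_p(V_S\xi)$ is a profile with charge $\xi$.

\begin{lemma}\label{lem:move}
Let $w$ be a profile with charge $\xi\in T_pY$, and let $R,K,\e>0$. If $p'$ is close enough to $p$, then every $\xi'\in T_{p'}Y$ with $|\xi'|\le K$ is the charge of a profile $w'$ such that $w'=w$ on $B_R$, $E(w')\le E(w)+\e$, and
\[
\int_{|x|>R}|\tau(w')|\le\int_{|x|>R}|\tau(w)|+|\xi'-\xi|+\e .
\]
\end{lemma}

\begin{proof}
Take $w'=\Pi(w+e)$ with $e=(1-\eta_R)\big(p'-p+V_S(\xi'-\xi)\big)$. As $S\to\infty$ and $p'\to p$, we have $\|e\|_\infty+\|de\|_2\to0$ and $\|\Delta e\|_1\le|\xi'-\xi|+o(1)$. Apply \eqref{eq:perturb}.
\end{proof}

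\subsection{Insertion}

\begin{lemma}[Insertion of one profile]\label{lem:insert}
Let $u:M\to Y$ be smooth, let $w$ be a profile with charge $\xi=\tau(u)(x_0)$, and let $0<\e<1$. Use normal coordinates at $x_0$, and define $s=s(r)$ by $s^{n-2}=(1-\e)|B_1|r^n$. For every large $R$ and all $r<r_0(R)$, there is a smooth map $u_r:M\to Y$ that equals $u$ outside a compact subset of $B_r$, equals $w(\cdot/s)$ on $B_{Rs}$, and satisfies
\begin{gather*}
\int_{B_r\setminus B_{Rs}}|\tau(u_r)|\le\e(1+|\xi|)\vol B_r,\qquad
\int_{B_{Rs}}|\tau(u_r)|\le(\|\tau(w)\|_1+\e)\vol B_r,\\
\|u_r-u\|_{W^{1,1}}\le\e\vol B_r,\qquad
\|du_r-du\|_2^2\le(E(w)+\e)\vol B_r .
\end{gather*}
\end{lemma}

\begin{proof}
Choose a radial $\chi\in C_c^\infty(B_1;[0,1])$ with $\int\chi=(1-\e)|B_1|$. Set
\[
p=u(x_0),\quad \mu=s^{n-2},\quad V=\Gamma*\chi(\cdot/r),\quad w_s=w(\cdot/s),\quad z=w_s-p-\mu\Gamma\xi .
\]
Then $s/r\to0$ as $r\to0$, and $|D^jV|\le Cr^{2-j}$. By Newton's theorem, $V=\mu\Gamma$ near $\partial B_r$. On $B_r$ define
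\[
u_r=\Pi(w_s+e),\qquad e=(1-\eta_{Rs})\big(u-p-V\xi-(1-\eta_{r/2})z\big).
\]
Here $|e|\le Cr$, and $e=0$ on $B_{Rs}$. For $|x|\ge2Rs$ we can also write
\[
u_r=\Pi(u+\widetilde e),\qquad \widetilde e=(\mu\Gamma-V)\xi+\eta_{r/2}z,
\]
so $u_r=u$ near $\partial B_r$. Fix $0<\delta<1/2$ and let $r\to0$.

On $B_r\setminus B_{\delta r}$ we have $|D^j(\eta_{r/2}z)|\le C_\delta(s/r)r^{2-j}$ for $j\le2$. Hence $|D^j\widetilde e|\le C_\delta r^{2-j}$ and $\Delta_g\widetilde e=-\chi(x/r)\xi+o(1)$. By \eqref{eq:perturb}, uniformly on this set,
\[
\tau(u_r)=(1-\chi(x/r))\xi+o(1),\qquad |u_r-u|+|du_r-du|=o(1).
\]
Note that the integral of $1-\chi(x/r)$ over $B_r$ is $(\e+o(1))\vol B_r$.

On $B_{\delta r}$ we compare $u_r$ with $w_s$. On $B_{2Rs}$ we have $|D^je|\le Crs^{-j}$, and on the rest of $B_{\delta r}$ we have $|De|+|D^2e|\le C$. Thus
\[
\int_{B_{\delta r}}\big(|De|^2+|D^2e|\big)\le C\delta^nr^n+Cr\mu,\qquad \int_{\R^n}\big(|\Delta w_s|+|Dw_s|^2\big)\le C\mu .
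\]
Moreover $|Dw_s|+|x||D^2w_s|\le C\mu|x|^{1-n}$. So replacing the Euclidean metric by $g$ changes $\Delta w_s$ and $\tau(w_s)$ by $O(r\mu)$ in $L^1(B_r)$. Now \eqref{eq:perturb} and the Cauchy--Schwarz inequality give
\[
\int_{B_{\delta r}}|\tau(u_r)-\tau_{\R^n}(w_s)|\le(C\delta+o(1))r^n,\qquad
\|du_r-du\|_{L^2(B_{\delta r})}\le\sqrt{\mu E(w)}+(C\delta+o(1))r^{n/2}.
\]
The second bound and the boundedness of $u_r$ also give $\|u_r-u\|_{W^{1,1}(B_{\delta r})}\le C\delta r^n$. The lemma follows by choosing $R$ with $\int_{|x|>R}|\tau(w)|<\e/2$, then $\delta$ small, and then $r$ small.
\end{proof}

\begin{proposition}\label{prop:insert}
Let $u:M\to Y$ be smooth, let $U\Subset M$ be open, and let $\varphi\in C(\overline U)$. Suppose that for each $x\in U$ there is a profile $w_x$ with charge $\tau(u)(x)$ and $\|\tau(w_x)\|_1<\varphi(x)$. Then for every $\e>0$ there is a smooth map $u'$, equal to $u$ outside a compact subset of $U$, such that
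\[
\int_U|\tau(u')|\le\int_U\varphi+\e,\qquad \|u'-u\|_{W^{1,1}}\le\e .
\]
If also $E(w_x)<\psi(x)$ for some $\psi\in C(\overline U)$, we can arrange that $\|du'-du\|_2^2\le\int_U\psi$.
\end{proposition}

\begin{proof}
For each $x\in U$ and every sufficiently small ball $B=B_r(x)$, Lemma \ref{lem:insert} gives a modification $u_r$ of $u$ in $B$ with
\[
\int_B|\tau(u_r)|\le\int_B\varphi,\qquad \|u_r-u\|_{W^{1,1}}\le\e\,\frac{\vol B}{\vol U},
\]
and with $\|du_r-du\|_2^2\le\int_B\psi$ if $\psi$ is given. By Vitali's covering theorem, finitely many disjoint such balls cover $U$ up to a set of arbitrarily small measure. Modify $u$ in each of them.
\end{proof}

\section{Stable costs}\label{sec:costs}

\subsection{Basic properties}

\begin{definition}
A \emph{cost} is an upper semicontinuous function $\ell:TY\to\R$ that is positively homogeneous of degree one and $1$-Lipschitz on each tangent space. It is \emph{stable} if
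\begin{equation}\label{eq:stable}
\ell(\xi)\le\int_{\R^n}\ell(\tau(w))\qquad\text{for every profile $w$ with charge $\xi$.}
\end{equation}
\end{definition}

A cost satisfies $|\ell(\xi)|\le|\xi|$ and may be negative. If $X$ is a Killing field, then $\Div\langle X(w),dw\rangle=\langle X(w),\tau(w)\rangle$. Integrating this gives
\begin{equation}\label{eq:flux}
\langle X,\xi\rangle=\int_{\R^n}\langle X(w),\tau(w)\rangle .
\end{equation}
So $\langle X,\cdot\rangle$ is a stable cost if $|X|\le1$.

\begin{lemma}\label{lem:stable}
Let $\ell$ be a stable cost.
\begin{enumerate}
\item[\upshape(i)] $\ell$ is sublinear on each tangent space.
\item[\upshape(ii)] $t\mapsto\ell(\gamma'(t))$ is nonincreasing along every geodesic $\gamma$.
\item[\upshape(iii)] If $Y$ is compact, then $\ell$ is continuous, and is constant along every geodesic.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\xi_1,\xi_2\in T_pY$ and $w=\Pi(p+V_S\xi_1+V_{2S}\xi_2)$. As $S\to\infty$, we have $w\to p$ uniformly, and $\tau(w)-D\Pi(w)(\rho_S\xi_1+\rho_{2S}\xi_2)\to0$ in $L^1$ by \eqref{eq:perturb}. The supports of $\rho_S$ and $\rho_{2S}$ are disjoint. So \eqref{eq:stable} and upper semicontinuity give $\ell(\xi_1+\xi_2)\le\ell(\xi_1)+\ell(\xi_2)$.

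(ii) Let $s<t$. Take smooth radial probability densities $f_k$ concentrating on the sphere $\{\Gamma=s-t\}$. By Newton's theorem, $t+\Gamma*f_k\to s$ uniformly on the support of $f_k$. The profile $\gamma(t+\Gamma*f_k)$ has charge $\gamma'(t)$ and tension $f_k\,\gamma'(t+\Gamma*f_k)$. Hence $\ell(\gamma'(t))\le\ell(\gamma'(s))$.

(iii) Let $\phi^t$ be the geodesic flow on $SY$, and let $\delta>0$ be less than the injectivity radius. We claim that
\begin{equation}\label{eq:lsc}
\ell(\phi^\delta\xi)\le\liminf_{\zeta\to\xi}\ell(\zeta)\qquad\text{for all }\xi\in SY.
\end{equation}
Indeed, for $\zeta$ near $\xi$, join the base point of $\zeta$ to that of $\phi^\delta\xi$ by the shortest geodesic. Its initial velocity is close to $\zeta$ and its final velocity is close to $\phi^\delta\xi$. So \eqref{eq:lsc} follows from (ii) and the Lipschitz property.

By (ii) and the invariance of the Liouville measure, $\ell$ is constant along almost every orbit. Choose $\zeta_k\to\xi$ on such orbits. For every $t\in\R$,
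\[
\ell(\phi^\delta\xi)\le\liminf_k\ell(\zeta_k)=\liminf_k\ell(\phi^t\zeta_k)\le\ell(\phi^t\xi).
\]
As $\xi$ and $t$ are arbitrary, $\ell$ is constant along all orbits. Then \eqref{eq:lsc} says that $\ell$ is also lower semicontinuous.
\end{proof}

\subsection{Relaxation}
Fix a cost $\ell$, a geodesic $\gamma:\R\to Y$ and a number $a\in[-1,1]$. A \emph{grounded profile} is a triple $(w,F,h)$, where $w$ is a profile, $F$ is a finite (possibly empty) union of disjoint closed balls, and $h$ is a smooth real function with $w=\gamma\circ h$ near $F$. Its \emph{price} is
\begin{equation}\label{eq:price}
P(w,F,h)=\int_{\R^n\setminus F}\ell(\tau(w))+a\int_F\Delta h .
\end{equation}
Rescaling by $s$ multiplies the price by $s^{n-2}$.

\begin{lemma}\label{lem:relax}
Define $\widehat\ell(\xi)$ either as the infimum of the prices of all grounded profiles with charge $\xi$, or as the infimum over those with $F=\emptyset$. If $\widehat\ell\ge0$ on the zero section, then $\widehat\ell$ is a stable cost and $\widehat\ell\le\ell$.
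\end{lemma}

\begin{proof}
Constant maps show that $\widehat\ell=0$ on the zero section, and scaling gives homogeneity. If $F\subset B_R$, the modification in Lemma \ref{lem:move} raises the price by at most $2\int_{|x|>R}|\tau(w)|+|\xi'-\xi|+\e$. Taking $R$ large, we see that $\widehat\ell$ is finite, $1$-Lipschitz on each tangent space, and upper semicontinuous. The profiles $\exp_p(V_S\xi)$ with $S\to\infty$ show that $\widehat\ell\le\ell$.

To prove stability, let $w$ be a profile with charge $\xi$. Let $U\subset\R^n$ be a ball, and let $\varphi>\widehat\ell(\tau(w))$ be continuous on $\overline U$. For each $x\in U$, choose a grounded profile $(w_x,F_x,h_x)$ with charge $\tau(w)(x)$ and price less than $\varphi(x)$. Insert $w_x$ into $w$ by Lemma \ref{lem:insert}, with $\e$ small depending on $x$ and with $R$ so large that $F_x\subset B_R$. On $B_{Rs}(x)$ the new map is an exact rescaled copy of $w_x$, and we ground it on the copy of $F_x$. On the rest of $B_r(x)$ its tension is small. So for all small $r$, the contribution of $B_r(x)$ to the price is at most $\int_{B_r(x)}\varphi$.

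Vitali's theorem now gives grounded profiles with charge $\xi$, which show that
\[
\widehat\ell(\xi)\le\int_U\varphi+\int_{\R^n\setminus U}|\tau(w)|.
\]
Let $\varphi$ decrease to the upper semicontinuous function $\widehat\ell(\tau(w))$, and then let $U$ exhaust $\R^n$.
\end{proof}

Taking $\ell=|\cdot|$ and $F=\emptyset$, we find that
\begin{equation}\label{eq:c}
c(\xi)=\inf\big\{\|\tau(w)\|_{L^1(\R^n)}:\ w\text{ is a profile with charge }\xi\big\}
\end{equation}
is a nonnegative stable cost. The function $c$ of $\wN$ is the lift of that of $N$. By Lemma \ref{lem:stable}(iii) on $N$, both are continuous and constant along geodesics.

\section{Grounding and duality}\label{sec:ground}

\subsection{The grounding theorem}

\begin{theorem}\label{thm:ground}
Let $\ell$ be a stable cost on $\wN$, and let $\gamma:\R\to\wN$ be a geodesic with $\ell(\gamma'(t))=a$ for all $t$. Then there is a stable cost $\ell'\le\ell$ such that
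\[
\ell'(\gamma'(t))=a,\qquad \ell'(-\gamma'(t))=-a\qquad\text{for all }t\in\R .
\]
\end{theorem}

\begin{proof}
Let $\ell'(\xi)$ be the infimum of \eqref{eq:price} over all grounded profiles with charge $\xi$. We will show that every grounded profile with zero charge has nonnegative price. This suffices. Indeed, Lemma \ref{lem:relax} then shows that $\ell'$ is a stable cost below $\ell$. The profile $\gamma(t-V_1)$, grounded on $\overline B_2$, gives $\ell'(-\gamma'(t))\le-a$. Together with $\ell'(\gamma'(t))\le a$ and sublinearity, this forces both equalities.

Suppose then that $(w,F,h)$ has charge $0\in T_p\wN$ and negative price.

\smallskip
\emph{Step 1. We may assume that $w=\gamma(0)$ outside a compact set.}
Replacing $w$ by $\Pi(p+\eta_R(w-p))$ changes the price by $O(1/R)$. So we may assume that $w=p$ outside a compact set. Fix a smooth map $\R^n\to\wN$ that equals $p$ on the unit cube and $\gamma(0)$ outside a compact set. Divide the cube into $k^n$ equal cubes, and place a copy of $(w,F,h)$ of size comparable to $1/k$ in each. The total price is at most $C-C^{-1}k^2$, which is negative for large $k$.

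\smallskip
\emph{Step 2. Connecting $F$ to infinity.}
Let $F_0$ be the complement of a large open ball, disjoint from $F$ and such that $w=\gamma(0)$ near $F_0$. Keeping $h$ near $F$, extend it to a smooth function on $\R^n$ that vanishes near $F_0$. Since $n\ge3$, we can join the balls of $F$ to $F_0$ by disjoint smooth embedded arcs that meet $F\cup F_0$ only at their ends, transversally. Prolong the arcs slightly into $F\cup F_0$. Let $\Sigma$ be their union, let $T$ be a thin closed tubular neighborhood of $\Sigma$, and let $\varrho$ be the normal distance to $\Sigma$ in $T$.

Each component of $T$ is an interval times a disc, and $w=\gamma\circ h$ near its two ends. Since $\wN$ is simply connected, there is a smooth homotopy $H:T\times[0,1]\to\wN$ from $w$ to $\gamma\circ h$ that is stationary near $F\cup F_0$. Fix a smooth $\vartheta:\R\to[0,1]$ with $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$ on $[2,\infty)$. For small $\delta>0$ put
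\[
\psi_\delta=\vartheta\Big(\frac{\log\varrho}{\log\delta}\Big),\qquad w_\delta(x)=H(x,\psi_\delta(x))\ \text{ on }T,\qquad w_\delta=w\ \text{ elsewhere}.
\]
On $\{\varrho<\delta\}$ we have $|\tau(w_\delta)|\le C(1+|d\psi_\delta|^2+|\Delta\psi_\delta|)$. Since $\Delta\log\varrho=(n-3)\varrho^{-2}+O(\varrho^{-1})$,
\[
\int_T\big(|d\psi_\delta|^2+|\Delta\psi_\delta|\big)\le
C\int_{\delta^2}^{\delta}\Big(\frac1{\varrho^2\log^2\delta}+\frac{n-3}{\varrho^2}+\frac1\varrho\Big)\varrho^{n-2}\,d\varrho\longrightarrow0 .
\]
So $(w_\delta,F,h)$ has negative price for small $\delta$. Replacing $w$ by $w_\delta$, we may assume that $w=\gamma\circ h$ near the closed connected set $Z=F\cup\Sigma\cup F_0$.

\smallskip
\emph{Step 3. Adding a large subharmonic function.}
Let $\e>0$. Choose a connected open set $O\supset Z$ with nonempty smooth compact boundary, such that $w=\gamma\circ h$ near $\overline O$ and
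\begin{equation}\label{eq:thin}
\int_{O\setminus F}|\tau(w)|=\int_{O\setminus F}|\Delta h|\le\e .
\end{equation}
Let $G_0$ be the harmonic function on $O$ that vanishes on $\partial O$ and tends to $1$ at infinity. Because $O$ is connected, $0<G_0<1$ on $O$ and $dG_0\ne0$ almost everywhere. Choose a smooth convex function $\beta$ on $[0,1]$ that vanishes near $0$, is affine near $1$, and has $\beta''>0$ on $G_0(F)$. Extend $G=\beta(G_0)$ by zero outside $O$. Then $G$ is smooth, and $\Delta G=\beta''(G_0)|dG_0|^2$ is nonnegative, compactly supported, and positive almost everywhere on $F$.

For $\Lambda>0$, let $W=\gamma(h+\Lambda G)$ on $O$ and $W=w$ elsewhere. By the expansion of harmonic functions at infinity, $W$ is a profile with charge
\[
\Big(\Lambda\int\Delta G\Big)\,\gamma'(\Lambda\beta(1)).
\]
For real $\lambda$ and $t$ we have $\ell(\lambda\gamma'(t))\le a\lambda+2\lambda_-$, where $\lambda_-=\max(-\lambda,0)$. So the stability of $\ell$, applied to $W$, gives
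\[
a\Lambda\int\Delta G\le\int_{\R^n\setminus O}\ell(\tau(w))+a\int_O(\Delta h+\Lambda\Delta G)+2\int_O(\Delta h+\Lambda\Delta G)_- .
\]
The two terms $a\Lambda\int\Delta G$ cancel. By dominated convergence, $\int_F(\Delta h+\Lambda\Delta G)_-\to0$ as $\Lambda\to\infty$. With \eqref{eq:thin} we obtain $0\le P(w,F,h)+4\e$. This is a contradiction for small $\e$.
\end{proof}

\subsection{Duality with Killing fields}

\begin{theorem}\label{thm:dual}
Suppose that $\wN$ is compact. For every stable cost $\ell$ on $\wN$ and every $\xi_0\in S\wN$, there is a Killing field $X$ with $\langle X,\cdot\rangle\le\ell$ and $\langle X,\xi_0\rangle=\ell(\xi_0)$. In particular,
\[
c(\xi)=|\xi|_\kk\qquad\text{for all }\xi\in TN .
\]
\end{theorem}

\begin{proof}
Extend $\xi_0$ to a dense sequence $(\xi_k)_{k\ge0}$ in $S\wN$, and let $\ell_0=\ell$. By Lemma \ref{lem:stable}(iii), every stable cost on $\wN$ is constant along every geodesic. So Theorem \ref{thm:ground} gives, inductively, stable costs $\ell_{k+1}\le\ell_k$ with $\ell_{k+1}(\pm\xi_k)=\pm\ell_k(\xi_k)$.

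The decreasing limit $\ell_\infty$ is a cost, and it is stable by dominated convergence. It is therefore sublinear, continuous and constant along geodesics. From $\ell_\infty(\pm\xi_k)\le\pm\ell_k(\xi_k)$ and sublinearity we get $\ell_\infty(\pm\xi_k)=\pm\ell_k(\xi_k)$. By density, $\ell_\infty$ is odd, and an odd sublinear function is linear. Thus $\ell_\infty=\langle X,\cdot\rangle$ for a continuous vector field $X$ such that $\langle X,\gamma'\rangle$ is constant along each geodesic.

This field is smooth. Indeed, given $p$, choose nearby points $p_1,\dots,p_{\dim N}$ such that the functions $d_i=d(p_i,\cdot)$ are smooth near $p$ and their gradients form a basis there. For $y$ near $p$,
\[
\langle X(y),\nabla d_i(y)\rangle=\big\langle X(p_i),\exp_{p_i}^{-1}(y)\big\rangle/d_i(y),
\]
which is smooth in $y$. Differentiating along geodesics now gives $\langle\nabla_\xi X,\xi\rangle=0$, so $X$ is Killing.

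For $\ell=c$ we have $|X|\le1$, whence $c\le|\cdot|_\kk$. The opposite inequality follows from \eqref{eq:flux}.
\end{proof}

\subsection{Grounding along a ray}
A \emph{ray} is a geodesic $[0,\infty)\to\wN$ that minimizes between any two of its points. The Busemann function of a ray $\gamma$ is $b(q)=\lim_{t\to\infty}(d(q,\gamma(t))-t)$. Call a unit vector $\nu\in T_q\wN$ \emph{regular} if $c|_{T_q\wN}$ is differentiable at $\nu$ with gradient $c(\nu)\nu$. If $\nu$ is regular, $\ell\le c$ is sublinear and $\ell(\pm\nu)=\pm c(\nu)$, then
\begin{equation}\label{eq:regular}
\ell(\xi)=c(\nu)\langle\nu,\xi\rangle\qquad\text{for all }\xi\in T_q\wN .
\end{equation}
Indeed, $\ell(\xi)\le\ell(\xi+t\nu)+\ell(-t\nu)\le c(\xi+t\nu)-c(t\nu)\to c(\nu)\langle\nu,\xi\rangle$ as $t\to\infty$, and a sublinear function below a linear one equals it.

\begin{lemma}\label{lem:ray}
Let $\gamma$ be a ray with Busemann function $b$, and let $a=c(\gamma')$. There is a stable cost $\ell\le c$ on $\wN$ with the following properties.
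\begin{enumerate}
\item[\upshape(i)] From each $q\in\wN$ there is a ray, which is a limit of minimizing segments from $q$ to $\gamma(t_k)$ with $t_k\to\infty$, whose initial velocity $\nu(q)$ satisfies $c(\nu(q))=a$ and $\ell(\pm\nu(q))=\pm a$. Moreover $\nu=-\nabla b$ almost everywhere.
\item[\upshape(ii)] If $a>0$ and $\nu(q)$ is regular for almost every $q$, then $b$ is convex.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $\gamma$ to $\R$, and let $\ell$ be the cost given by Theorem \ref{thm:ground} applied to $c$.

(i) On $[0,\infty)$ the function $f(t)=d(q,\gamma(t))-t$ is bounded, Lipschitz and nonincreasing. So it has points of differentiability $t_k\to\infty$ with $f'(t_k)\to0$. Let $\nu_k$ and $\zeta_k$ be the initial and final velocities of a minimizing segment from $q$ to $\gamma(t_k)$. The first variation formula gives $\langle\zeta_k,\gamma'(t_k)\rangle=1+f'(t_k)$, so $|\zeta_k-\gamma'(t_k)|\to0$. Therefore
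\[
c(\nu_k)=c(\zeta_k)\to a,\qquad \ell(-\nu_k)\le\ell(-\zeta_k)\to-a,
\]
where the inequality is Lemma \ref{lem:stable}(ii) on the reversed segment. Let $\nu(q)$ be a limit point of the $\nu_k$. Then $c(\nu(q))=a$, and sublinearity gives $\ell(\pm\nu(q))=\pm a$. The $1$-Lipschitz function $b$ decreases with unit speed along the limit ray. So $\nu=-\nabla b$ wherever $b$ is differentiable.

(ii) By \eqref{eq:regular}, $\ell=-a\,db$ at almost every point. By Fubini's theorem, almost every geodesic $\sigma$ satisfies $(b\circ\sigma)'=-\ell(\sigma')/a$ at almost every time. The right side is nondecreasing, so $b\circ\sigma$ is convex. By continuity this holds for every geodesic.
\end{proof}

\section{Criteria for flexibility and for smoothness}\label{sec:iteration}

\subsection{The iteration}

\begin{proposition}\label{prop:flex}
If $c\equiv0$, then $N$ is flexible.
\end{proposition}

\begin{proof}
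By Lemma \ref{lem:move}, compactness of $SN$ and scaling, there is $\Lambda>0$ such that every $\xi\in TN$ is the charge of a profile with
\begin{equation}\label{eq:gain}
\|\tau(w)\|_1\le\tfrac14|\xi|,\qquad E(w)\le\Lambda|\xi| .
\end{equation}
Let $u$ and $U$ be as in Definition \ref{def:flexible}, let $\e>0$, and put $\alpha=1+\int_U|\tau(u)|$. Fix countable bases of the topologies of $U$ and $N$ consisting of nonempty proper open subsets, and enumerate all pairs of their elements as $(U_j,O_j)_{j\ge0}$. The functional $I_j(v)=\int_{U_j}\dist_{\R^L}(v,N\setminus O_j)$ is $1$-Lipschitz on $L^1$.

We construct smooth maps $v_j$, equal to $u$ outside compact subsets of $U$, such that $v_0=u$, $I_j(v_{j+1})>0$, and
\begin{equation}\label{eq:induction}
\int_U|\tau(v_j)|<2^{-j}\alpha,\qquad \|dv_{j+1}-dv_j\|_2^2<2^{-j}\Lambda\alpha,\qquad \|v_{j+1}-v_j\|_1<\e_j .
\end{equation}
Here $\e_j=2^{-j-1}\min\{\e,I_0(v_1),\dots,I_{j-1}(v_j)\}$.

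Given $v_j$, apply Proposition \ref{prop:insert} with the profiles \eqref{eq:gain}, taking $\varphi$ and $\psi$ slightly larger than $|\tau(v_j)|/4$ and $\Lambda|\tau(v_j)|$. This gives a map $v'$ that satisfies the strict inequalities required of $v_{j+1}$ in \eqref{eq:induction}. Next pick $x\in U_j$ and a profile $w$ with charge $\tau(v')(x)$ and $w(0)\in O_j$. Such a profile exists, since $\exp_p(V_1\xi)$ is constant on $B_1$ and $N$ is connected. Insert $w$ into $v'$ at $x$ by Lemma \ref{lem:insert}. For small $r$ the strict inequalities persist, and the resulting map $v_{j+1}$ has $I_j(v_{j+1})>0$.

By \eqref{eq:induction}, $v_j-u$ converges strongly in $H^1_0(U)$ to some $v-u$. Hence $A(v_j)(dv_j,dv_j)\to A(v)(dv,dv)$ in $L^1(U)$. Since $\tau(v_j)\to0$ in $L^1(U)$, the map $v$ is weakly harmonic in $U$. We have $\|v-v_{j+1}\|_1\le\frac12I_j(v_{j+1})$, so $I_j(v)>0$ for all $j$. This is property (b). Finally $\|v-u\|_1\le\e$ and $\|dv-du\|_2\le4\sqrt{\Lambda\alpha}$. Taking $\e=1/k$ gives the required sequence.
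\end{proof}

\begin{remark}
These solutions are strong $H^1$ limits of smooth maps, so their singularities carry no topological charge. If $u$ is constant, then $\tau(v_j)\to0$ in $L^1(M)$. In that case $v$ is weakly harmonic on all of $M$ and constant outside $U$, so unique continuation fails as well.
\end{remark}

\subsection{Smoothness}
We use the lifting theorem of Bethuel and Chiron \cite{BC}: a map $u\in H^1(B,N)$ on a ball has a lift $\widetilde u\in H^1(B,\wN)$. Sobolev lifts are unique up to deck transformations. We also use that continuous weakly harmonic maps are smooth. The next proof follows classical lines; compare \cite{HKW}.

\begin{proposition}\label{prop:smooth}
If $N$ has no focal points, or is finitely covered by a $2$-torus with a nonzero Killing field, then every weakly harmonic map into $N$ is smooth.
\end{proposition}

\begin{proof}
Work on a small ball, with a lift $\widetilde u$.

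Suppose that $N$ has no focal points. For $q\in\wN$, the function $f_q=\sqrt{1+d(q,\cdot)^2}-1$ is smooth and proper, and has positive definite Hessian. Its gradient and Hessian are bounded, the latter by Hessian comparison. So we may test the equation with cutoff multiples of $\nabla f_q(\widetilde u)$, and obtain
\[
\Delta_g f_q(\widetilde u)=\nabla^2f_q(d\widetilde u,d\widetilde u)\ge0 .
\]
Thus $\widetilde u$ is locally bounded, and locally $\Delta_gf_q(\widetilde u)\ge C^{-1}|du|^2$. The Riesz measure of a bounded subharmonic function has finite potential at every point. Hence $d(\cdot,x_0)^{2-n}|du|^2$ is integrable near each $x_0$, and $r^{2-n}\int_{B_r(x_0)}|du|^2\to0$. By the Poincar\'e inequality, there is $q=q(r)$ with $r^{-n}\int_{B_r(x_0)}d(q,\widetilde u)^2\to0$. The mean value inequality for $f_q(\widetilde u)$ then shows that the essential oscillation of $\widetilde u$ on $B_{r/2}(x_0)$ tends to zero. So $u$ is continuous.

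In the second case, the Killing field has no zeros, since each would have index $+1$. So $\wN$ is $\R^2$ with a metric $dy^2+f(y)^2d\theta^2$, where $f$, $1/f$ and $f'$ are bounded. The components of $\widetilde u=(y,\theta)$ satisfy
\[
\Div_g\big(f(y)^2\,d\theta\big)=0,\qquad \Delta_g y=f(y)f'(y)|d\theta|^2 .
\]
By De Giorgi's theorem, $\theta$ is H\"older continuous, and locally $\int_{B_r}|d\theta|^2\le Cr^{n-2+\kappa}$ for some $\kappa>0$. The Green potential of the right side of the second equation is therefore continuous, and so is $y$.
\end{proof}

\begin{lemma}\label{lem:focal}
Suppose that for every geodesic $\sigma:[0,\infty)\to\wN$ there is a convex $1$-Lipschitz function $b$ on $\wN$ with $b(\sigma(t))=b(\sigma(0))-t$. Then $N$ has no focal points.
\end{lemma}

\begin{proof}
All geodesics of $\wN$ minimize, so there are no conjugate points. Taking $\sigma$ to run from $q$ through $p$, we see that $d(p,\cdot)$ is the supremum of the convex functions $b-b(p)$. It is therefore convex. This means that $\langle J,J'\rangle(t)\ge0$ for each Jacobi field $J$ that vanishes at an earlier time.

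Suppose that $J\not\equiv0$, $J(0)=0$ and $\langle J,J'\rangle(t)=0$ for some $t>0$. Extended by zero to $[-1,t]$, this field has zero index form and is not a Jacobi field. The Jacobi field $J_1$ with the same end values then has negative index form. That is, $\langle J_1,J_1'\rangle(t)<0$, a contradiction.
\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:finite}}
(i) If $\kk=0$, then $c\equiv0$ by Theorem \ref{thm:dual}, and $N$ is flexible by Proposition \ref{prop:flex}.

Conversely, let weakly harmonic maps $u_k$ converge weakly to a smooth map $u$ on a ball. A subsequence of their lifts converges weakly in $H^1$, and almost everywhere, to a lift of $u$. The laws \eqref{eq:Noether} pass to the limit, so $|\tau(u)|_\kk=0$. If $0\ne X\in\kk$, this fails for $u=\pi\circ\gamma\circ h$ with $\langle X,\gamma'\rangle\ne0$ and $\Delta h\ne0$. So $N$ is not flexible.

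(ii) By Theorem \ref{thm:dual}, Proposition \ref{prop:insert} applies with $\varphi=|\tau(u)|_\kk+\e$. This proves ``$\le$''.

For ``$\ge$'', let $u_k\to u$ in $W^{1,1}(U)$, and let $B\subset U$ be a small ball. Pass to a subsequence that realizes $\liminf\int_B|\tau(u_k)|$, and along which the lifts $\widetilde u_k$ converge almost everywhere to a lift $\widetilde u$ of $u$. Then $d\widetilde u_k$ converges in $L^1$, so $\widetilde u$ is a $W^{1,1}$ lift and hence smooth. The $\kk^*$-valued functions
\[
X\longmapsto\langle X(\widetilde u_k),\tau(\widetilde u_k)\rangle=\Div_g\langle X(\widetilde u_k),d\widetilde u_k\rangle
\]
thus converge in distributions to the corresponding function for $\widetilde u$. Give $\kk^*$ the norm dual to $\|\cdot\|_\infty$. Lower semicontinuity of the $L^1$ norm yields
\[
\int_B|\tau(u)|_\kk\le\liminf_k\int_B|\tau(u_k)|_\kk\le\liminf_k\int_B|\tau(u_k)| .
\]
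Sum over disjoint balls that cover almost all of $U$. \qed

\subsection{Proof of Theorem \ref{thm:surfaces}}
Part (i) is Proposition \ref{prop:smooth}. If $\wN$ is a sphere, Theorem \ref{thm:finite} decides flexibility. In that case a conformal diffeomorphism $\omega:S^2\to\wN$ gives the singular weakly harmonic map $\pi\circ\omega(x'/|x'|)$, where $x'=(x_1,x_2,x_3)$.

Now let $\wN$ be noncompact. By Proposition \ref{prop:flex}, it suffices to show that $c\not\equiv0$ implies the hypothesis of (i). Passing to a double cover, we may assume that $N$ is orientable.

\smallskip
\emph{Step 1. There is a ray $\gamma$ with $a=c(\gamma')>0$.}
On a closed orientable surface, a shortest closed curve in a nontrivial free homotopy class lifts to a geodesic of $\wN$ that minimizes between any two of its points \cite{Morse,Hedlund}. Two classes with nonzero intersection number give two such geodesics that cross transversally at some point $p$.

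Suppose that $c$ vanishes on all rays. Then $c=0$ on $T_p\wN$ by sublinearity. Hence $c$ vanishes in both directions along every geodesic through a point of the orbit $\pi_1(N)p$. Let $q\in\wN$. The minimizing segments from $q$ to this orbit cannot all lie on one geodesic through $q$, since the orbit is uniformly discrete and grows at least quadratically. So $c=0$ on $T_q\wN$, again by sublinearity. Thus $c\equiv0$, a contradiction.

\smallskip
\emph{Step 2. The torus.}
Let $\ell$, $\nu$ and $b$ be given by Lemma \ref{lem:ray} for this ray. Sublinearity and $\ell(\pm\nu)=\pm a$ give $\ell(\xi+t\nu)=\ell(\xi)+ta$ for all real $t$. Since the tangent spaces are two-dimensional, the odd part of $\ell$ is therefore linear:
\[
\tfrac12\big(\ell(\xi)-\ell(-\xi)\big)=\langle X,\xi\rangle,\qquad |X|\le1,\qquad \langle X,\nabla b\rangle=-a\ \text{ a.e.}
\]
By Lemma \ref{lem:stable}(ii), $\langle X,\sigma'\rangle$ is nonincreasing along every geodesic $\sigma$. So the symmetric part of the distribution $\nabla X$ is nonpositive. It is thus a measure, dominated by $-\Div X$. Testing with a cutoff, and using the quadratic area growth of $\wN$, we get $(-\Div X)(B_R)\le CR$ for $R\ge1$.

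Since $B_R$ contains about $R^2$ fundamental domains, there are translates $X_k$ of $X$ by deck transformations with $(-\Div X_k)(B_k)\to0$. Let $b_k$ be the corresponding translates of $b$, normalized to vanish at the center of $B_k$. Along a subsequence, $X_k\to X_\infty$ weakly$^*$ in $L^\infty$ and $b_k\to b_\infty$ locally uniformly. Then $X_\infty$ is a bounded distributional Killing field, and it is smooth by elliptic regularity. Passing to the limit in
\[
\Div(b_kX_k)=-a+b_k\Div X_k
\]
gives $\Div(b_\infty X_\infty)=-a$. So $X_\infty\ne0$.

If $N$ has constant curvature, it is flat and (i) holds. Otherwise the Killing fields of $\wN$ form a line. Deck transformations preserve the supremum norm, so they send $X_\infty$ to $\pm X_\infty$. Hence $X_\infty$ descends to $N$ or to a double cover, and (i) holds.

\smallskip
\emph{Step 3. Higher genus: $c=a$ on all rays.}
Fix an auxiliary hyperbolic metric on $N$, with circle at infinity $S^1_\infty$. By Morse's theorem \cite{Morse}, minimizing segments of $\wN$ lie within a uniform Hausdorff distance of the hyperbolic segments with the same ends. We use the following standard consequences. Each ray has an endpoint in $S^1_\infty$, which depends continuously on its initial velocity. Two rays with the same endpoint stay at bounded distance. The rays in Lemma \ref{lem:ray}(i) have the same endpoint as the given ray. The compact set $\mathcal R_q$ of initial velocities of rays from $q$ is mapped onto $S^1_\infty$.

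Distinct rays from $q$ do not meet again. Two of them with the same endpoint bound a sector that accumulates only at this endpoint, and sectors with different endpoints are disjoint. So all but countably many points of $S^1_\infty$ are reached by exactly one ray from $q$. Fix $q$ and such a point $\theta_0$, with initial velocity $\nu_0$.

Let $\sigma$ be any ray, with endpoint $\theta$. Orbits of $\pi_1(N)$ are dense in $S^1_\infty$, so there are deck transformations $T_k$ with $T_k\theta\to\theta_0$. Lemma \ref{lem:ray}(i), applied to $T_k\sigma$, gives $\nu_k\in\mathcal R_q$ with endpoint $T_k\theta$ and $c(\nu_k)=c(\sigma')$. Then $\nu_k\to\nu_0$, so $c(\sigma')=c(\nu_0)$. Hence $c$ has the same value $a>0$ on all rays.

\smallskip
\emph{Step 4. Higher genus: there are no focal points.}
For each $q$, all but countably many $\nu\in\mathcal R_q$ are limits of points of $\mathcal R_q$ from both sides. At such a point, both one-sided derivatives of $c$ along the unit circle vanish, by Step 3. As $c$ is convex and homogeneous, $\nu$ is regular.

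Consider the set of pairs $(q,\theta)$ such that some ray from $q$ to $\theta$ has a nonregular initial velocity. This set is $\s$-compact, and its section at each $q$ is countable. By Fubini's theorem and Lemma \ref{lem:ray}(ii), for almost every $\theta$ the Busemann functions of rays ending at $\theta$ are convex.

Now let $\theta\in S^1_\infty$ be arbitrary. Take a limit of such rays from a fixed point, and of their Busemann functions. We obtain a ray $\sigma_0$ ending at $\theta$ and a convex $1$-Lipschitz function $b$ with $b(\sigma_0(t))=-t$. For any ray $\sigma$ ending at $\theta$, the function $b(\sigma(t))+t$ is bounded, convex and nondecreasing, and hence constant. If $v$ is a subgradient of $b$ at $\sigma(0)$, then $|v|\le1$ and $\langle v,\sigma'(0)\rangle\le-1$, so $\sigma'(0)=-v$. Thus there is only one ray from each $q$ to each $\theta$.

The map $\mathcal R_q\to S^1_\infty$ is therefore a homeomorphism, and $\mathcal R_q$ is the whole unit circle. So every geodesic $[0,\infty)\to\wN$ is a ray and has a function $b$ as above. By Lemma \ref{lem:focal}, $N$ has no focal points. \qed

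\begin{remark}\label{rem:spheres}
A closed surface without conjugate points has no nonconstant harmonic map from any $S^l$, $l\ge2$. Indeed, lift such a map to $\wN$, and take polar coordinates $dr^2+f(r,\theta)^2d\theta^2$ about a point outside its image. The angle lifts to a real function on $S^l$ with $\Div(f^2d\theta)=ff_\theta|d\theta|^2$. It is constant by the strong maximum principle, and then $r$ is harmonic, hence constant.

Gulliver \cite{Gulliver} constructed closed surfaces of higher genus with focal points but no conjugate points. For every $n\ge3$, stationary harmonic maps into such a surface are smooth by Theorem \ref{thm:Lin}, while the surface is flexible by Theorem \ref{thm:surfaces}.
\end{remark}

\subsection{Proof of Theorem \ref{thm:transitive}}
By Propositions \ref{prop:flex} and \ref{prop:smooth}, we must show that $N$ has no focal points if $c\not\equiv0$. The flow is transitive and preserves volume, so some geodesic of $N$ has all of $SN$ as its forward limit set. Let $\gamma$ be a lift of it. Since $c$ is continuous and constant along geodesics, $c=a|\cdot|$ with $a>0$. In particular, all unit vectors are regular.

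First, $\wN$ is noncompact. Otherwise Theorem \ref{thm:dual} gives a Killing field $X\ne0$. The function $\langle X,\cdot\rangle$ takes finitely many values on the finitely many translates of the orbit $\gamma'$, whose union is dense in the connected space $S\wN$. It is therefore constant. Being odd, it vanishes, a contradiction.

Apply Theorem \ref{thm:ground} to $c$ and $\gamma$. By \eqref{eq:regular}, the resulting cost equals $a\langle\gamma'(t),\cdot\rangle$ on $T_{\gamma(t)}\wN$. Let $T>0$, and let $\sigma:[0,l]\to\wN$ be a minimizing segment from $\gamma(s)$ to $\gamma(s+T)$. Lemma \ref{lem:stable}(ii) gives
\[
\langle\gamma'(s+T),\sigma'(l)\rangle\le\langle\gamma'(s),\sigma'(0)\rangle .
\]
By the first variation formula, $s\mapsto d(\gamma(s),\gamma(s+T))$ is nonincreasing.

The function $\xi\mapsto d(p,\exp_p(T\xi))$, $\xi\in S_p\wN$, descends to a continuous function on $SN$. We have shown that it is monotone along an orbit whose forward limit set is $SN$, so it is constant. The noncompact manifold $\wN$ contains a ray, so the constant is $T$. Thus all geodesics of $\wN$ minimize. Their Busemann functions are convex by Lemma \ref{lem:ray}(ii), and Lemma \ref{lem:focal} completes the proof. \qed

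\end{document}
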